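\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\CV}{{\mathcal V}}
\newcommand{\CY}{{\mathcal Y}}
\newcommand{\DC}{{\rm DC}}
\newcommand{\nr}{{\rm nr}}
\newcommand{\re}{{\rm re}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\ev}{{\mathbf e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Almost reducibility on flat tori]{Almost reducibility of quasi-periodically driven Schr\"odinger equations on flat tori}
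\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Schr\"odinger equation on a flat torus of any dimension, with a small smooth potential which is quasi-periodic in time, is almost reducible for every Diophantine frequency vector. No Melnikov condition is imposed and no parameter is excluded. This extends Eliasson's almost reducibility theorem to the infinite-dimensional equation of Eliasson and Kuksin. For potentials of arbitrary size, we show that almost reducibility is an open property, equivalent to subpolynomial growth of the phase derivatives of the propagator. It implies that the quasi-energy spectral measures have packing dimension zero and, for analytic potentials, that the energy exchanged with each drive grows at most polylogarithmically.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the linear Schr\"odinger equation
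\begin{equation}\label{eq}
i\partial_t u=-\Delta u+V(\theta+t\omega,x)u,\qquad x\in\T_\Gamma:=\R^n/\Gamma .
\end{equation}
Here $\Gamma\subset\R^n$ is an arbitrary lattice, $\theta\in\T^d:=(\R/2\pi\Z)^d$ is the {\it phase}, and $V\in C^\infty(\T^d\times\T_\Gamma,\R)$ is the {\it potential}. Throughout, the {\it frequency} $\omega$ is Diophantine: for some $0<\gamma\le1$ and $\tau\ge0$ it belongs to
$$
\DC(\gamma,\tau):=\big\{\omega\in\R^d:\ |\omega|\le\gamma^{-1},\ \ |k\cdot\omega|\ge\gamma|k|^{-\tau}\ \ \forall\,k\in\Z^d\setminus\{0\}\big\},
$$
where $|\cdot|$ is the $\ell^1$ norm. We write $U_V(t,\theta)$ for the propagator $u(0)\mapsto u(t)$ on $\CH=L^2(\T_\Gamma)$.

Changes of variables do not preserve multiplication operators, so we work with general {\it families} $P:\T^d\to\mathcal B(\CH)$ of bounded operators. Let $X=-i\nabla$ and
$$
P^\sharp(\theta,z):=e^{iz\cdot X}P(\theta)e^{-iz\cdot X},\qquad z\in\R^n .
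$$
We call $P$ {\it smooth} (resp.\ {\it analytic}) if $P^\sharp$ is $C^\infty$ (resp.\ real analytic) for the operator norm. For integers $s\ge0$ we set
$$
\|P\|_s:=\sum_{|\alpha|\le s}\frac1{\alpha!}\sup\|\partial^\alpha_{\theta,z}P^\sharp\|,\qquad
[P]_s:=\sum_{|\alpha|\le s}\frac1{\alpha!}\sup\|\partial^\alpha_{\theta}P\| .
$$
Both norms are submultiplicative. The norm $\|P\|_s$ controls the norm of $P(\theta)$ on $H^s(\T_\Gamma)$, and for a potential it is the $C^s$ norm. A unitary family $B$ {\it conjugates} a self-adjoint family $V$ to $V'$ if
$$
U_V(t,\theta)B(\theta)=B(\theta+t\omega)U_{V'}(t,\theta),\qquad\forall\,t,\theta .
$$

\begin{defi}\label{def}
We say that $V$ is almost reducible if there are smooth unitary families $B_j$ which conjugate $V$ to $Z_j+R_j$, where $Z_j$ is a bounded self-adjoint operator independent of $\theta$, $R_j$ is a smooth family, and
$$\|B_j\|_s^2\,\|R_j\|_s\longrightarrow0\qquad\text{for every }s.$$
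\end{defi}

Thus the equation is conjugated arbitrarily close to autonomous ones, and the error is still small after the conjugacy is undone. A control of this kind also comes with the local theory in finite dimensions, see \cite{Ka}.

\subsection{Almost reducibility at every Diophantine frequency}
Our main result is the following.

\begin{theorem}\label{thm-local}
There are an integer $s_0$ and a number $\sigma>0$, depending only on $n,d,\tau$, with the following property. For every $v>0$ there is $\varepsilon_0=\varepsilon_0(\Gamma,d,\gamma,\tau,v)>0$ such that, if $V_0$ is smooth and independent of $\theta$ and
$$\|V_0\|_{2s_0}\le v,\qquad \|V-V_0\|_{2s_0}\le\varepsilon_0,$$
then $V$ is almost reducible for every $\omega\in\DC(\gamma,\tau)$. More precisely, for every large $L$, a smooth unitary family $B_L$ conjugates $V$ to $Z_L+R_L$, with $Z_L$ independent of $\theta$ and
\begin{equation}\label{est}
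\|B_L\|_s\le C_sL^{s},\qquad \|Z_L\|_s\le C_sL^{s+1},\qquad\|R_L\|_s\le C_{s,p}L^{-p},\qquad\forall\,s,p\ge0 .
\end{equation}
If $V$ is analytic, then moreover
\begin{equation}\label{est-an}
\|R_L\|_s\le C_s\exp(-L^\sigma).
\end{equation}
\end{theorem}

We recall the background. Eliasson proved that finite-dimensional quasi-periodic linear systems with Diophantine frequency are almost reducible when they are close to a constant. He did so first for ${\rm sl}(2,\R)$ \cite{E92} and then for matrices of any size \cite{E01}. See Krikorian \cite{Kr} for compact groups and Chavaudret \cite{Ch} for a version in a fixed strip. Reducibility itself can fail \cite{E02}. The strength of these theorems is that nothing is assumed on the eigenvalues of the constant part. Their smallness thresholds, however, depend on the size of the matrices.

For partial differential equations, KAM theory has instead given reducibility after the exclusion of frequencies which violate second order Melnikov conditions. We mention Kuksin \cite{Ku}, Bambusi--Graffi \cite{BG} and Montalto--Procesi \cite{MoP} in one space dimension. In higher dimension, Eliasson--Kuksin \cite{EK} proved that \eqref{eq} on the square torus, with a small analytic potential, is reducible for most $\omega$. The excluded set depends on $V$, and these results give no information on it.

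At a prescribed frequency, the available results mainly concern Sobolev norms. Bourgain \cite{B1} proved logarithmic upper bounds for Diophantine $\omega$ and analytic $V$ when $n=1$, and when $n=2$ with $V$ small. He also gave examples with unbounded norms. For general time dependence see \cite{B2,De,BM,WX}. The normal forms of \cite{De,BGMR,BLM} make the remainder more and more smoothing, but do not make it tend to zero. Liang--Zhao--Zhou \cite{LZZ} proved almost reducibility for quadratic perturbations of the one-dimensional harmonic oscillator, a problem which reduces exactly to ${\rm sl}(2,\R)$. They also report an almost reducibility result of Eliasson for the wave equation. To our knowledge, the validity of Eliasson's theorem for \eqref{eq} was open even on the circle. Theorem \ref{thm-local} settles it on all flat tori. Note that \eqref{est-an} is an estimate in $C^s$ norms. We do not claim convergence in a fixed complex strip.

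\subsection{Potentials of arbitrary size}
Theorem \ref{thm-local} follows from a criterion which requires no smallness. Let
$$
g_s(V,T):=\sup_{0\le t\le T}[U_V(t,\cdot)]_s .
$$
In general one only has $g_s(V,T)=O(T^s)$.

\begin{theorem}\label{thm-global}
Let $\omega\in\DC(\gamma,\tau)$ and let $V$ be smooth. The following are equivalent:
\begin{enumerate}
\item $V$ is almost reducible;
\item $g_s(V,T)=O(T^\epsilon)$ as $T\to\infty$, for all $s$ and all $\epsilon>0$;
\item $\liminf_{T\to\infty}g_{s_0}(V,T)/T<1$.
\end{enumerate}
They imply \eqref{est}, and \eqref{est-an} if $V$ is analytic. The smooth $V$ which satisfy them form an open set for $\|\cdot\|_{2s_0}$. This set contains every smooth $V$ which depends on $\theta$ only through $\theta_1$.
\end{theorem}

In particular, small quasi-periodic perturbations of a time-periodic potential of any size are almost reducible. The equivalence of (1) and (2) is analogous to the equivalence of almost reducibility and subcriticality in Avila's theory of one-frequency ${\rm SL}(2,\R)$ cocycles \cite{Av}.

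\subsection{Quasi-energy spectrum and energy exchange}
The {\it quasi-energy operator} of \eqref{eq} (see \cite{JL}) is
$$K_V:=-i\partial_\omega-\Delta+V\quad\text{on }L^2(\T^d;\CH),\qquad\partial_\omega:=\omega\cdot\nabla_\theta .$$
For periodic driving and growing spectral gaps, Howland \cite{Ho} proved that the quasi-energy operator has no absolutely continuous spectrum. We obtain this conclusion for several frequencies and without gaps.

\begin{theorem}\label{thm-spec}
Let $\omega\in\DC(\gamma,\tau)$ and let $V$ be smooth and almost reducible, for instance as in Theorem \ref{thm-local}.
\begin{enumerate}
\item All spectral measures of $K_V$ are carried by a Borel set of packing dimension zero. In particular, $K_V$ has no absolutely continuous spectrum.
\item For every $\epsilon>0$, every phase, every solution with $\|u(0)\|=1$, and $1\le j\le d$,
$$\Big|\int_0^T\langle u(t),(\partial_{\theta_j}V)(\theta+t\omega)u(t)\rangle\,dt\Big|\le C_\epsilon T^\epsilon,\qquad T\ge2 .$$
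If $V$ is analytic, the right-hand side can be replaced by $C(\log T)^{2/\sigma}$.
\end{enumerate}
\end{theorem}

Up to the factor $\omega_j$, the integral in (2) is the work done by the $j$-th drive. Hence frequency conversion at a positive rate, as described by Martin--Refael--Halperin \cite{MRH}, cannot occur under the hypotheses of Theorem \ref{thm-local}, however resonant the levels are with the drives.

\subsection{Other operators and optimality}
The definitions above make sense when $-\Delta$ and $X=(X_1,\dots,X_n)$ are replaced by self-adjoint operators $D$ and $X_j$ which are diagonal in a common orthonormal basis. We allow $n=0$, in which case smoothness refers to $\theta$ alone.

\begin{theorem}\label{thm-other}
Theorems \ref{thm-local}--\ref{thm-spec} hold for smooth self-adjoint families $V$ in each of the following cases.
\begin{enumerate}
\item $n=0$, and every interval of length $R\ge1$ contains at most $CR^\vartheta$ eigenvalues of $D$, counted with multiplicity, where $\vartheta<1$. The constants then depend on $C$ and $\vartheta$.
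\item $\CH=\ell^2(\N)$, $n=1$, $Xe_a=a^2e_a$, and $D$ is an arbitrary real diagonal operator.
\item $n=0$, and $D$ is an arbitrary Hermitian $m\times m$ matrix. Here one can take $\varepsilon_0=c\,m^{-s_0}$, with $c$ and $s_0$ independent of $m$ and $D$.
\end{enumerate}
\end{theorem}

Case (1) applies whenever the counting function of $D$ is $c\lambda^\vartheta+O(1)$, as for Laplacians on compact metric graphs and for $-\partial_x^2+x^4$. Case (2) covers all perturbations whose matrix elements decay rapidly together with their $\theta$-derivatives. The next result shows that the restrictions in our theorems are needed.

\begin{prop}\label{prop-sharp}
Let $d\ge2$ and $\omega\in\DC(\gamma,\tau)$.
\begin{enumerate}
\item There is a smooth real potential on $\T^d\times\T$ which is not almost reducible.
\item Theorem \ref{thm-other}(1) is false for $\vartheta=1$.
\item For infinitely many $m$ there are Hermitian $m\times m$ systems $D+V(\theta)$ which are not almost reducible and satisfy $\|V\|_s\le C_sm^{-1/2}$ for all $s$.
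\end{enumerate}
\end{prop}

So for $d\ge2$ the threshold for unitary systems of size $m$ lies between two negative powers of $m$.

\subsection{Ideas of the proofs}
Join two Fourier modes if their momenta and energies differ by at most $L$. By a lemma of Bourgain, the connected components have at most $L^\kappa$ elements, wherever they lie. After one preliminary conjugacy, the equation is block diagonal for these components up to $O(L^{-\infty})$ (Section \ref{sec-block}). We therefore need a finite-dimensional theory whose constants are {\it polynomial} in the size of the matrices.

The KAM step of Section \ref{sec-kam} has this property. It first removes all non-resonant terms, as in Hou--You \cite{HY}, and only then applies a rotation of the type used by Moser--P\"oschel \cite{MP} and Eliasson \cite{E92,E01}. For ${\rm sl}(2,\R)$ this order of operations appears in Leguil--You--Zhao--Zhou \cite[Proposition 3.1]{LYZZ}. For large matrices it has an advantage: the rotated matrix need not be non-resonant. A single rotation, read off from a spanning forest of the resonance graph, is enough, and no separation of scales is required. The strip shrinks by a power of the dimension, which is harmless because the new error is exponentially small.

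To start the iteration without smallness, we average a finite rank projection along the flow and extract a conjugacy from the result (Section \ref{sec-global}). This is a quantitative form of the classical construction of eigenfunctions from precompact orbits, and again all losses are polynomial.

\section{Preliminaries}

\subsection{Clusters}
From now on $\CH=\ell^2(\CI)$ with $\CI$ finite or countable, $De_a=\lambda_ae_a$, and $X_je_a=\xi_{a,j}e_a$, where $\lambda_a\in\R$ and $\xi_a\in\R^n$. The equation is $i\partial_tu=(D+V(\theta+t\omega))u$. For $L\ge1$, join $a,b\in\CI$ when
$$|\lambda_a-\lambda_b|+|\xi_a-\xi_b|\le L .$$
The connected components are the {\it $L$-clusters}. For $L'\ge L$, each $L'$-cluster is a union of $L$-clusters. Our only hypothesis on $(D,X)$ is:
\begin{itemize}
\item[(C)] There are an integer $\kappa\ge1$ and $L_0\ge1$ such that, for $L\ge L_0$, every $L$-cluster has at most $L^\kappa$ elements.
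\end{itemize}

\begin{lemma}\label{lem-cluster}
Hypothesis {\rm (C)} holds for $\T_\Gamma$, with $\kappa=\kappa(n)$, and in the three cases of Theorem \ref{thm-other}. In case (3) it holds with $\kappa=1$ and $L_0=m$.
\end{lemma}

\begin{proof}
For $\T_\Gamma$, the $\xi_a$ run through the dual lattice and $\lambda_a=\xi_a\cdot\xi_a$. We use the chain lemma of Bourgain \cite{B2}, extended to all lattices by Berti--Maspero \cite[Section 2.1]{BM}. It states that, for $L\ge2$, a sequence of distinct modes in which consecutive terms are joined has length at most $C_2(\Gamma)L^{C_1(n)}$. An $L$-cluster therefore lies in a ball of radius $C_2L^{C_1+1}$, which gives (C).

In case (1), a cluster with at least $m$ elements contains $m$ eigenvalues in an interval of length $mL$. So $m\le C(mL)^\vartheta$, that is, $m\le C'L^{\vartheta/(1-\vartheta)}$. In case (2), if $a<b$ are joined then $b\le b^2-a^2\le L$. So every cluster is a singleton or lies in $[1,L]$. Case (3) is trivial.
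\end{proof}

\subsection{Propagators}
For a self-adjoint family $V$ which is smooth in $\theta$, the Dyson series defines $U_V$ and shows that $g_s(V,T)$ is finite. Integrals in time are strong integrals. We have
\begin{align}
U_V(t+t',\theta)&=U_V(t,\theta+t'\omega)\,U_V(t',\theta),\label{cocycle}\\
U_{V'}(t,\theta)&=U_V(t,\theta)-i\int_0^tU_V(t-t',\theta+t'\omega)\,(V'-V)(\theta+t'\omega)\,U_{V'}(t',\theta)\,dt'.\label{duhamel}
\end{align}
The next lemma does not use (C).

\begin{lemma}\label{lem-prop}
\begin{enumerate}
\item If $2T\,g_s(V,T)\,[V'-V]_s\le1$, then $g_s(V',T)\le2g_s(V,T)$.
\item If $B$ conjugates $V$ to $V'$, then it conjugates $V+P$ to $V'+B^*PB$ for self-adjoint $P$. The numbers $g_s(V,T)$ and $g_s(V',T)$ differ by a factor at most $[B]_s^2$.
\item If $B$ conjugates $V$ to $Z+R$ with $Z$ independent of $\theta$, and $2T[R]_s\le1$, then $g_s(V,T)\le2[B]_s^2$.
\item If $V$ is almost reducible, then $\liminf_{T\to\infty}g_s(V,T)/T=0$ for every $s$.
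\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{duhamel}, $g_s(V',T)\le g_s(V,T)+\frac12g_s(V',T)$, which is (1). Assertion (2) follows from uniqueness in \eqref{duhamel} and submultiplicativity. Since $g_s(Z,T)=1$, (3) follows from (1) and (2). For (4), Definition \ref{def} allows us to choose $T_j\to\infty$ with $2T_j[R_j]_s\le1$ and $[B_j]_s^2/T_j\to0$.
\end{proof}

\subsection{Matrix systems}
For a matrix-valued function $F$ on $\T^d$ and $r\ge0$, let
$$|F|_r:=\sum_{k\in\Z^d}\|\widehat F(k)\|\,e^{r|k|},$$
with the operator norm on the coefficients. This norm is submultiplicative and invariant under adjoints. A unitary $B$ transforms the Hermitian system $i\dot u=H(\theta+t\omega)u$ into the system with matrix
$$B\star H:=B^*HB-iB^*\partial_\omega B,$$
and $(BB')\star H=B'\star(B\star H)$. For a constant Hermitian $A$, the operator
$$\CL_AF:=-i\partial_\omega F+AF-FA$$
is a derivation, $(\CL_AF)^*=-\CL_A(F^*)$, and
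\begin{equation}\label{star}
B\star(A+F)=A+B^*\CL_AB+B^*FB .
\end{equation}

\section{A KAM step with polynomial dependence on the dimension}\label{sec-kam}

\subsection{Resonances}
Let $A$ be a Hermitian $m\times m$ matrix. We work in an orthonormal basis in which $A=\diag(\mu_1,\dots,\mu_m)$, so that $\CL_A$ multiplies $\widehat F_{ab}(k)$ by $k\cdot\omega+\mu_a-\mu_b$. Given $N\ge1$, set
$$\eta:=\gamma\,m^{-1}(mN)^{-\tau},\qquad\Theta:=m/\eta .$$
A triple $(a,b,k)$ with $|k|\le N$ is {\it resonant} if $|k\cdot\omega+\mu_a-\mu_b|<\eta$, and {\it non-resonant} otherwise. Accordingly we split $F=F^\re+F^\nr+F^>$, where $F^>$ contains the modes $|k|>N$. The three parts of a Hermitian $F$ are Hermitian. Comparing the operator norm with the Hilbert--Schmidt norm gives
\begin{equation}\label{proj}
|F^\nr|_r\le m|F|_r,\qquad|\CL_A^{-1}F^\nr|_r\le\Theta|F|_r,
\end{equation}
where $\CL_A^{-1}$ is the inverse of $\CL_A$ on non-resonant functions.

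\begin{lemma}\label{lem-res}
There are $k_1,\dots,k_m\in\Z^d$ with $|k_a|\le mN$ such that every resonant triple $(a,b,k)$ satisfies $k=k_a-k_b$. Consequently, for $S(\theta):=\diag(e^{ik_a\cdot\theta})$, the matrices $S^*F^\re S$ and $S\star A=A+\diag(k_a\cdot\omega)$ are constant for every $F$, and $|S|_r\le m\,e^{rmN}$.
\end{lemma}

\begin{proof}
Regard each resonant triple $(a,b,k)$ as an edge from $b$ to $a$ with label $k$. The reversed edge has label $-k$. Choose a spanning forest of this multigraph. Put $k_a=0$ at one vertex of each tree, and define the other $k_a$ by requiring $k=k_a-k_b$ on the edges of the forest. Then $|k_a|\le mN$.

Let $(a,b,k)$ be any resonant triple. The path from $b$ to $a$ in the forest has at most $m-1$ edges. Summing along it gives
$$|k_a-k_b|\le(m-1)N,\qquad|(k_a-k_b)\cdot\omega+\mu_a-\mu_b|\le(m-1)\eta .$$
Thus $l=k-k_a+k_b$ satisfies $|l|\le mN$ and $|l\cdot\omega|<m\eta=\gamma(mN)^{-\tau}$. The Diophantine condition forces $l=0$. The other assertions are immediate.
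\end{proof}

\subsection{The step}

\begin{prop}\label{prop-kam}
Let $r>0$, $N\ge\max(1,2/r)$ and $r'=1/(mN)$. If $F$ is Hermitian and
\begin{equation}\label{small}
|F|_r\le\frac{\gamma}{40\,m^4(mN)^\tau},
\end{equation}
then there are a unitary $B$ and a constant Hermitian $A'$ such that
$$B\star(A+F)=A'+F',\qquad|B|_{r'}\le3m,\qquad|F'|_{r'}\le e^{-Nr/2}.$$
\end{prop}

\begin{proof}
Let $\varepsilon=|F|_r$. Then \eqref{small} reads $40m^2\Theta\varepsilon\le1$. Consider the closed ball of Hermitian non-resonant functions $\Xi$ with $|\Xi|_r\le2m\varepsilon$. For such $\Xi$, the function $Y=\CL_A^{-1}\Xi$ is skew-Hermitian and $|Y|_r\le2m\Theta\varepsilon\le1/20$. As $\CL_A$ is a derivation, $e^{-Y}\CL_Ae^Y=\int_0^1e^{-t\,\ad_Y}\Xi\,dt$. Hence by \eqref{star},
$$e^Y\star(A+F)=A+\Xi+F+\CQ(\Xi),$$
where
$$\CQ(\Xi):=\int_0^1(e^{-t\,\ad_Y}-1)\,\Xi\,dt+(e^{-\ad_Y}-1)F .$$
For $0\le t\le1$, as operators for the norm $|\cdot|_r$,
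$$\|e^{-t\,\ad_Y}-1\|\le4|Y|_r,\qquad\|e^{-t\,\ad_Y}-e^{-t\,\ad_{Y'}}\|\le4|Y-Y'|_r .$$
So $\CQ$ has Lipschitz constant at most
$$8m\Theta\varepsilon+4\Theta(2m+1)\varepsilon\le20m\Theta\varepsilon\le\frac1{2m}$$
on the ball. Since $\CQ(0)=0$, we get $|\CQ(\Xi)|_r\le\varepsilon$. By \eqref{proj}, the map $\Xi\mapsto-(F+\CQ(\Xi))^\nr$ preserves the ball and is a contraction. At its fixed point,
$$e^Y\star(A+F)=A+G^\re+G^>,\qquad G:=F+\CQ(\Xi),\qquad|G|_r\le2\varepsilon .$$

Take $S$ from Lemma \ref{lem-res}, and put
$$B:=e^YS,\qquad A':=S\star A+S^*G^\re S,\qquad F':=S^*G^>S .$$
Then $A'$ is constant. We have $|S|_{r'}\le em$ and $r'\le r/2$. Therefore $|B|_{r'}\le e^{21/20}m\le3m$ and $|F'|_{r'}\le2e^2m^2\varepsilon\,e^{-Nr/2}\le e^{-Nr/2}$.
\end{proof}

\section{Global to local reduction}\label{sec-global}

We now show that a system whose propagator stays concentrated on low Fourier modes for a long time is conjugate to a nearly constant one.

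\begin{prop}\label{prop-global}
There are an integer $c=c(d,\tau)\ge2$ and $M_0=M_0(d,\gamma,\tau)$ with the following property. Let $M\ge M_0$ and $T\ge M^c$. Let $H$ be a Hermitian $m\times m$ trigonometric polynomial such that $m$, the degree of $H$ and $|H|_0$ are at most $M$. Suppose that its propagator $U$ satisfies
\begin{equation}\label{tail}
\sum_{|k|>M}\|\widehat U(t,k)\|\le\frac1T,\qquad0\le t\le T .
\end{equation}
Then there are a unitary $B$ and a constant Hermitian $A$ such that, for $r=M^{-c}$,
$$B\star H=A+F,\qquad|B|_r\le M^c,\qquad|F|_r\le M^c/T .$$
\end{prop}

\begin{proof}
Call a rectangular matrix-valued trigonometric polynomial {\it moderate} if its size, its degree and its norm $|\cdot|_0$ are at most $M^{O(1)}$, with exponents depending only on $d$ and $\tau$. Call it {\it negligible} if its product with $T$ is moderate. Both classes are stable under sums, under $\partial_\omega$, and under multiplication by moderate functions. We use these rules a bounded number of times. Write $K=-i\partial_\omega+H$.

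{\it Step 1: an approximately invariant frame.} Let $W(t,\theta)=U(t,\theta)^*$. Differentiating \eqref{cocycle} at $t'=0$ gives
\begin{equation}\label{backward}
\partial_tU=\partial_\omega U-iUH(\theta),\qquad\text{that is,}\qquad\partial_tW=iKW .
\end{equation}
Let $\Pi$ be the Fourier truncation to $|k|\le2M$. Identify the range of $\Pi$ in $L^2(\T^d;\C^m)$ with $\C^\ell$ through Fourier coefficients, and let $\ev(\theta):\C^\ell\to\C^m$ be evaluation at $\theta$. Let $\Lambda$ be the Hermitian $\ell\times\ell$ matrix of $\Pi K\Pi$. Both $\ev$ and $\Lambda$ are moderate.

Write $\Pi W(t,\cdot)=\ev\,w(t)$, where $w(t)$ is an $\ell\times m$ matrix. By Parseval's identity, $\|w(t)\|\le1$. We have
$$\ev\,(\dot w-i\Lambda w)=i\,\Pi H(1-\Pi)W,\qquad K(\ev w)-\ev\Lambda w=(1-\Pi)H\,\Pi W .$$
Since $H$ has degree at most $M$, only the modes $|k|>M$ of $W$ contribute to the right-hand sides. Hence by \eqref{tail},
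\begin{equation}\label{w}
\|\dot w-i\Lambda w\|\le M/T,\qquad|K(\ev w)-\ev\Lambda w|_0\le M/T .
\end{equation}
Define
$$\rho:=\frac1T\int_0^Tw(t)w(t)^*\,dt,\qquad\Phi:=\ev\rho .$$
Then $\Phi$ is moderate, of degree at most $2M$. Integrating the derivative of $ww^*$ and using \eqref{w}, we find $\|\Lambda\rho-\rho\Lambda\|\le(2M+1)/T$. Therefore
\begin{equation}\label{E}
E:=K\Phi-\Phi\Lambda=\frac1T\int_0^T\big(K(\ev w)-\ev\Lambda w\big)w^*\,dt+\ev(\Lambda\rho-\rho\Lambda)
\end{equation}
is negligible.

The matrix $\Phi(0)\ev(0)^*$ is the time average of $(\Pi W)(\Pi W)^*$ at $\theta=0$. As $W$ is unitary, it lies within $3/T\le1/2$ of the identity. Thus there is a constant moderate $\ell\times m$ matrix $Q$ with $\Phi(0)Q=I$.

{\it Step 2: the Gram matrix.} Let $G=\Phi^*\Phi$, which has degree at most $4M$. From \eqref{E} and its adjoint,
$$\CL_\Lambda G=\Phi^*E-E^*\Phi .$$
Apply the splitting of Section \ref{sec-kam} to the matrix $\Lambda$, with $N=4M$. Then $G^>=0$, and $G^\nr$ is negligible by \eqref{proj}. Lemma \ref{lem-res} gives a moderate unitary $S$ with $S(0)=I$ such that $\Lambda':=S\star\Lambda$ is constant, and $S^*GS$ is a constant plus a negligible function.

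Put $P=\Phi SQ$. This is a moderate $m\times m$ function with $P(0)=I$, and
$$KP=\Phi S\Lambda'Q+ESQ .$$
Consequently both
$$P^*P=Q^*(S^*GS)Q\qquad\text{and}\qquad P^*(KP)=Q^*(S^*GS)\Lambda'Q+P^*ESQ$$
are moderate constants up to negligible terms. Evaluating the first at $\theta=0$ shows that $P^*P-I$ is negligible.

{\it Step 3: normalization.} Take $c$ larger than the exponents met so far. With $r=M^{-c}$, all the above polynomials satisfy $|\cdot|_r\le e|\cdot|_0$. Since $T\ge M^c$, we have $|P^*P-I|_r\le1/2$. The binomial series defines $J=(P^*P)^{-1/2}$, with
$$|J-I|_r+|\partial_\omega J|_r\le M^{O(1)}/T .$$
The square matrix $B=PJ$ is unitary, $|B|_r\le M^{O(1)}$, and
$$B\star H=B^*(KB)=J\,P^*(KP)\,J-iJP^*P\,\partial_\omega J$$
lies within $M^{O(1)}/T$ of a constant for $|\cdot|_r$. Let $A$ be the mean of $B\star H$, which is Hermitian. The exponents $O(1)$ do not depend on $c$, so enlarging $c$ finishes the proof.
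\end{proof}

\section{Reduction to finite blocks}\label{sec-block}

The matrix elements of a smooth family decay in $\xi_a-\xi_b$, but not in $\lambda_a-\lambda_b$. One conjugacy corrects this. Instead of an iterated normal form as in \cite{De}, we adapt a smoothing argument for cocycles of $C^*$-dynamical systems, see Kishimoto \cite{Ki}.

\begin{prop}\label{prop-block}
Let $V$ be a smooth self-adjoint family. There is a smooth unitary family $B^0$ which conjugates $V$ to a smooth self-adjoint family $\widetilde V$ with the following property. For each $L\ge1$ there is a self-adjoint trigonometric polynomial $V_L$ of degree at most $L$, block diagonal for the $L$-clusters, such that
\begin{equation}\label{approx}
\|B^0\|_p+\|\widetilde V\|_p\le C_p,\qquad\|\widetilde V-V_L\|_s\le C_pL^{s-p},\qquad 0\le s\le p .
\end{equation}
Here $C_p$ depends only on $p,d,n,\gamma$ and an upper bound for $\|V\|_p$. If $V$ is analytic, then $\|\widetilde V-V_L\|_s\le C_se^{-hL}$ for some $h>0$. If $V$ depends only on $\theta_1$, so does $V_L$.
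\end{prop}

\begin{proof}
{\it Step 1: the conjugacy.} The automorphisms
$$\beta_t(P)(\theta):=e^{itD}P(\theta+t\omega)e^{-itD}$$
preserve every norm $\|\cdot\|_p$. The unitary families $\CY(t)(\theta):=U_V(t,\theta)^*e^{-itD}$ satisfy
\begin{equation}\label{Y}
\CY(t+t')=\CY(t)\beta_t(\CY(t')),\qquad\CY(t)=I+i\int_0^t\CY(t')\beta_{t'}(V)\,dt' .
\end{equation}
Hence $\|\CY(t)-I\|_0\le|t|\,\|V\|_0$, and the Dyson series gives $\|\CY(t)\|_p\le e^{|t|\,\|V\|_p}$. If $V$ is analytic, then $V^\sharp$ is bounded and holomorphic in a complex strip. The same series then extends $\CY(t)^\sharp$ to this strip, with a bound $e^{C|t|}$.

Let $\chi$ be the centered Gaussian density of standard deviation $\frac14(1+\|V\|_0)^{-1}$, and put
$$G_t:=\int_\R\chi(t'-t)\,\CY(t')\,dt'=\CY(t)\,\beta_t(G_0).$$
Then $\|G_0-I\|_0\le1/4$, so every $G_t$ is invertible. The integral formula shows that $G_t^\sharp(\theta,z)$ is smooth in $(t,\theta,z)$, and analytic if $V$ is. Let $B^t:=G_t(G_t^*G_t)^{-1/2}$ be the unitary part of $G_t$. Taking the unitary part commutes with left and right multiplication by unitaries, so
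\begin{equation}\label{Bt}
B^t=\CY(t)\,\beta_t(B^0).
\end{equation}
Near $t=0$ the square root is given by the binomial series. Thus $(B^t)^\sharp$ has the same regularity as $G_t^\sharp$ there. At $t=0$, its derivatives of order at most $p$ in $(\theta,z)$ and $p+1$ in $t$ are bounded by a constant $C_p$ as in the statement.

By \eqref{Bt}, $\widetilde\CY(t):=(B^0)^*B^t$ satisfies the first identity in \eqref{Y}. It is unitary and norm differentiable at $0$. So $\widetilde V:=-i\widetilde\CY'(0)$ is self-adjoint and $\widetilde\CY'(t)=i\widetilde\CY(t)\beta_t(\widetilde V)$. By uniqueness for the integral equation in \eqref{Y}, we have $\widetilde\CY(t)(\theta)=U_{\widetilde V}(t,\theta)^*e^{-itD}$. In view of \eqref{Bt}, this says that $B^0$ conjugates $V$ to $\widetilde V$.

We also obtain $\beta_t(\widetilde V)=-i(B^t)^*\partial_tB^t$. Therefore
$$\CV(\theta,z,t):=e^{i(z\cdot X+tD)}\,\widetilde V(\theta)\,e^{-i(z\cdot X+tD)}=\beta_t(\widetilde V)^\sharp(\theta-t\omega,z)$$
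is norm smooth near $z=t=0$. Translations in $(z,t)$ act on $\CV$ by unitary conjugation. Hence $\CV$ is smooth everywhere and $\sup\|\partial^\alpha\CV\|\le C_{|\alpha|}$. In the analytic case, $\sup\|\partial^\alpha\CV\|\le C^{|\alpha|+1}|\alpha|!$.

{\it Step 2: truncation.} Fix a real even Schwartz function $\varphi$ on $\R^{d+n+1}$ whose Fourier transform equals $1$ for $|\zeta|\le1/2$ and vanishes for $|\zeta|\ge1$. Let $\varphi_L=L^{d+n+1}\varphi(L\,\cdot)$ and $V_L(\theta):=(\varphi_L*\CV)(\theta,0,0)$. The $k$-th Fourier coefficient of the $(a,b)$ entry of $V_L$ is that of $\widetilde V$ multiplied by
$$\widehat\varphi\big(L^{-1}(k,\ \xi_a-\xi_b,\ \lambda_a-\lambda_b)\big).$$
This gives the degree and the block structure.

The function $f=\CV-\varphi_L*\CV$ satisfies $\varphi_{L/4}*f=0$, so
$$\sup\|f\|=\sup\|f-\varphi_{L/4}*f\|\le CL^{-1}\max_j\sup\|\partial_jf\| .$$
The same holds for every derivative of $f$. Iterating $j$ times, we get
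$$\sup\|\partial^\alpha f\|\le C(C/L)^j\max_{|\alpha'|=j}\sup\|\partial^{\alpha+\alpha'}\CV\|,$$
with $C=C(d,n)$. Since $f(\theta,z,0)=(\widetilde V-V_L)^\sharp(\theta,z)$, the choice $j=p-s$ gives \eqref{approx}. In the analytic case take $j=\lfloor hL\rfloor$ with $h$ small. Finally, the whole construction commutes with translations in $\theta$, which proves the last assertion.
\end{proof}

\section{Almost reducibility}

\subsection{A finite-time criterion}

\begin{theorem}\label{thm-crit}
Assume {\rm (C)} and $\omega\in\DC(\gamma,\tau)$. There are $s_0$ and $\sigma>0$, depending only on $d,\tau,\kappa$, and $C_*=C_*(d,n,\gamma,\tau,\kappa,v)\ge2$, with the following property. Let $V$ be a smooth self-adjoint family with $\|V\|_{2s_0}\le v$. If
$$g_{s_0}(V,T)\le T\qquad\text{for some }T\ge T_*(v):=C_*L_0^{s_0},$$
then for every large $L$ there is a conjugacy satisfying \eqref{est}, and also \eqref{est-an} if $V$ is analytic. In particular, $V$ is almost reducible.
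\end{theorem}

\begin{proof}
With $c$ from Proposition \ref{prop-global}, set
$$b:=c(\kappa+2),\qquad q:=\big\lceil b^2\big(6\kappa+3+(\kappa+2)\tau\big)\big\rceil,\qquad s_0:=2(q+b)+d+1,\qquad\sigma:=\frac1{3b}.$$
Note that $b\ge2\kappa+4$. Take $B^0,\widetilde V,V_L$ from Proposition \ref{prop-block}. For an $L$-cluster $\Omega$, let $H_{L,\Omega}$ be the restriction of $D+V_L$ to $\C^\Omega$. Say that $L$ is {\it $\delta$-good} if for every $L$-cluster $\Omega$ there are a unitary $B_\Omega$ and a constant Hermitian $A_\Omega$ such that
\begin{equation}\label{good}
B_\Omega\star H_{L,\Omega}=A_\Omega+F_\Omega,\qquad|B_\Omega|_{L^{-b}}\le L^b,\qquad|F_\Omega|_{L^{-b}}\le\delta .
\end{equation}
In Steps 1 and 2, constants depend only on $d,n,\gamma,\tau,\kappa,v$, and ``large'' means larger than $L_0$ and than such a constant.

{\it Step 1: the first scale.} Let $L=T^{1/(q+b)}$, which is large if $C_*$ is. We show that $L$ is $L^{-q}$-good. By Lemma \ref{lem-prop}(2) and \eqref{approx},
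$$g_{s_0}(\widetilde V,T)\le CT,\qquad\|\widetilde V-V_L\|_{s_0}\le CL^{-s_0}=CL^{-d-1}T^{-2}.$$
So $g_{s_0}(V_L,T)\le2CT$ by Lemma \ref{lem-prop}(1).

Let $\Omega$ be an $L$-cluster, $a\in\Omega$, and $M=L^{\kappa+2}$. On $\Omega$ the eigenvalues of $D$ vary by at most $L^{\kappa+1}$. Hence $H=H_{L,\Omega}-\lambda_a$ satisfies $|H|_0\le L^{\kappa+1}+C\le M$, and its size and degree are at most $M$. Its propagator $U$ is a block of $e^{it\lambda_a}U_{V_L}$, so for $0\le t\le T$,
$$\sum_{|k|>M}\|\widehat U(t,k)\|\le CT\,M^{d-s_0}\le CT\,L^{d-s_0}=\frac C{LT}\le\frac1T .$$
Since $M^c=L^b\le T$, Proposition \ref{prop-global} gives \eqref{good} with $\delta=L^b/T=L^{-q}$.

{\it Step 2: induction.} We claim that if $L$ is large and $L^{-q}$-good, then every $L'\in[L^b,L^{b^2}]$ is $e^{-L'}$-good.

Let $\Omega'$ be an $L'$-cluster, with $m\le L'^\kappa$ elements, and let $r=1/L'\le L^{-b}$. Form the direct sums $B,A,F$ of $B_\Omega,A_\Omega,F_\Omega$ over the $L$-clusters $\Omega\subset\Omega'$. There are at most $m$ summands, so
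$$|B|_r\le L'^{\kappa+1},\qquad|F|_r\le L'^\kappa L^{-q}.$$
The restriction $P$ of $V_{L'}-V_L$ to $\C^{\Omega'}$ has degree at most $L'$. Thus by \eqref{approx},
$$|P|_r\le e|P|_0\le C[V_{L'}-V_L]_{d+1}\le CL^{d+1-2s_0}\le L^{-q}.$$
We have $B\star H_{L',\Omega'}=A+F+B^*PB$. Using $L\ge L'^{1/b^2}$ and the definition of $q$, we get
$$|F+B^*PB|_r\le2L'^{2\kappa+2}L^{-q}\le2L'^{-4\kappa-(\kappa+2)\tau-1}.$$
For large $L$ this implies \eqref{small} with $N=2L'^2$. Proposition \ref{prop-kam} provides a further conjugacy $B'$, with error at most $e^{-Nr/2}=e^{-L'}$ on the strip $r'=1/(mN)\ge L'^{-b}$. Moreover $|BB'|_{r'}\le3L'^{2\kappa+1}\le L'^b$. This proves the claim.

Let $L_1$ be the scale of Step 1. Since $e^{-L}\le L^{-q}$ for large $L$, the claim applies successively to $L_1,L_1^b,L_1^{b^2},\dots$. We conclude that
\begin{equation}\label{allgood}
\text{every }L\ge L_1^b\text{ is }e^{-L}\text{-good}.
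\end{equation}

{\it Step 3: assembling the blocks.} Constants may now depend on $V$. For $L\ge L_1^b$, let $B$, $F$ and $Z$ be the direct sums of $B_\Omega$, $F_\Omega$ and $A_\Omega-D|_\Omega$ over all $L$-clusters. On block diagonal operators, commutation with $X_j$ or with $D$ has norm at most $2L^{\kappa+1}\le L^b$. Together with Cauchy estimates in $\theta$, this shows that $B$ and $F$ are smooth, with
$$\|B\|_s\le C_sL^{b(s+1)},\qquad\|F\|_s\le C_sL^{bs}e^{-L}.$$
The blockwise identity $Z=B^*(DB-BD)+B^*V_LB-iB^*\partial_\omega B-F$ gives $\|Z\|_0\le CL^{2b}$. Hence $\|Z\|_s\le C_sL^{b(s+2)}$.

The family $B$ conjugates $V_L$ to $Z+F$. By Lemma \ref{lem-prop}(2), $B^0B$ conjugates $V$ to $Z+R$, where
$$R=F+B^*(\widetilde V-V_L)B .$$
By Proposition \ref{prop-block}, $\|R\|_s$ decays faster than any power of $L$, and exponentially if $V$ is analytic. Taking $L^{2b}$ as the new parameter gives \eqref{est} and \eqref{est-an}.
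\end{proof}

\subsection{Applications of the criterion}
The proofs below and in Section \ref{sec-spec} use only (C). By Lemma \ref{lem-cluster}, they therefore also prove Theorem \ref{thm-other}.

\begin{proof}[Proof of Theorem \ref{thm-local}]
Let $T=T_*(v+1)$ and $\varepsilon_0=1/(2T)$. Then $\|V\|_{2s_0}\le v+1$. Since $g_{s_0}(V_0,T)=1$, Lemma \ref{lem-prop}(1) gives $g_{s_0}(V,T)\le2\le T$, and Theorem \ref{thm-crit} applies. For $m\times m$ matrices we have $\kappa=1$ and $L_0=m$, so $\varepsilon_0=(2C_*)^{-1}m^{-s_0}$, as stated in Theorem \ref{thm-other}(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-global}]
Lemma \ref{lem-prop}(4) shows that (1) implies (3), and clearly (2) implies (3). If (3) holds, Theorem \ref{thm-crit} gives (1), \eqref{est} and, in the analytic case, \eqref{est-an}. Lemma \ref{lem-prop}(3) with $L=T^\epsilon$ then gives $g_s(V,T)\le CT^{2s\epsilon}$ for large $T$. This is (2).

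Let $V$ be almost reducible. By (2), there is $T\ge T_*(\|V\|_{2s_0}+1)$ with $g_{s_0}(V,T)\le T/2$. If $V'$ is smooth and $\|V'-V\|_{2s_0}\le T^{-2}$, then $g_{s_0}(V',T)\le T$ by Lemma \ref{lem-prop}(1). So $V'$ is almost reducible by Theorem \ref{thm-crit}. This proves openness.

Finally, suppose that $V$, and hence $V_L$, depends only on $\theta_1$. Let $U$ be the propagator of $H=H_{L,\Omega}-\lambda_a$, where $a\in\Omega$ and $L\ge L_0$. By \eqref{backward},
$$\omega_1\partial_{\theta_1}U=-iH(\theta+t\omega)\,U+iU\,H(\theta).$$
We have $|\omega_1|\ge\gamma$ and $[H]_{s_0}\le CL^{\kappa+1}$. Induction on the order of differentiation gives $g_{s_0}(V_L,T)\le CL^{(\kappa+1)s_0}$ for all $T$. Choose $T=L^{(\kappa+1)s_0+1}$. Since $\|\widetilde V-V_L\|_{s_0}$ decays faster than any power of $L$, Lemma \ref{lem-prop}(1) and (2) give $g_{s_0}(V,T)\le CT/L$ for large $L$. Thus (3) holds.
\end{proof}

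\section{Quasi-energy spectrum -- Proof of Theorem \ref{thm-spec}}\label{sec-spec}

(1) The group generated by $K_V=-i\partial_\omega+D+V$ is
$$(e^{itK_V}\psi)(\theta)=U_V(t,\theta)^*\psi(\theta+t\omega).$$
So multiplication by $B^0$ is a unitary equivalence between $K_V$ and $K:=K_{\widetilde V}$. Packing dimension is countably stable. It is therefore enough to treat the spectral measure $\nu$ of $K$ for a basis vector $\psi=e^{ik_0\cdot\theta}e_a$.

By Theorem \ref{thm-global}, the hypothesis of Theorem \ref{thm-crit} holds, and so does \eqref{allgood}. Let $L$ be a large integer and $\Omega$ the $L$-cluster of $a$. Let $v_j$ be an orthonormal eigenbasis of $A_\Omega$, with eigenvalues $\mu_j$. The functions $\phi_{k,j}=e^{ik\cdot\theta}B_\Omega(\theta)v_j$ form an orthonormal basis of $L^2(\T^d;\C^\Omega)$, and
\begin{equation}\label{quasi}
\|(K-k\cdot\omega-\mu_j)\phi_{k,j}\|\le\delta_L:=e^{-L}+\|\widetilde V-V_L\|_0 .
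\end{equation}
By the bound on $B_\Omega$ in \eqref{good}, $\psi$ lies within $L^be^{-L}$ of the span of those $\phi_{k,j}$ with $|k-k_0|\le L^{b+1}$. There are at most $L^{C}$ of them, with $C=C(d,\tau,\kappa)$.

Let $\Sigma_L$ be the union of the closed intervals of radius $\sqrt{\delta_L}$ around the corresponding numbers $k\cdot\omega+\mu_j$. By \eqref{quasi} and the spectral theorem,
$$\nu(\R\setminus\Sigma_L)^{1/2}\le L^{C}\sqrt{\delta_L}+L^be^{-L}.$$
Since $\delta_L$ decays faster than any power of $L$, the Borel--Cantelli lemma shows that $\nu$ is carried by $\bigcup_l\bigcap_{L\ge l}\Sigma_L$. For any $p$ and all large $L$, each of these intersections is covered by $L^C$ intervals of length $L^{-p}$. It thus has upper box dimension zero, and the union has packing dimension zero.

(2) By \eqref{duhamel},
$$U_V(T,\theta)^*\,\partial_{\theta_j}U_V(T,\theta)=-i\int_0^TU_V(t,\theta)^*\,(\partial_{\theta_j}V)(\theta+t\omega)\,U_V(t,\theta)\,dt .$$
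So the integral in the theorem is bounded by $g_1(V,T)$, which is $O(T^\epsilon)$ by Theorem \ref{thm-global}. If $V$ is analytic, take $L=(2\log T)^{1/\sigma}$ in \eqref{est} and \eqref{est-an}. For large $T$, Lemma \ref{lem-prop}(3) gives $g_1(V,T)\le C(\log T)^{2/\sigma}$. \qed

\appendix
\section{Proof of Proposition \ref{prop-sharp}}

By Lemma \ref{lem-prop}(4), it suffices to construct examples with $g_1(V,T)\ge cT$ for all large $T$. Our examples depend only on $(\theta_1,\theta_2)$, so we take $d=2$. After a reflection, $\omega_2>0$. Put $t_0=\pi/\omega_2$. The examples in (1) and (3) use the pumping mechanism of \cite{MRH}.

\smallskip
(1) We first construct a smooth real potential $V^+(t,x)$, compactly supported in $0<t<t_0$, which steers the state $1$ at time $0$ to $e^{ix}$ at time $t_0$. All states are normalized to have mean square $1$.

Suppose that two smooth zero-free solutions of the free equation, with the same winding number $w$ in $x$, are given near two disjoint closed time intervals. They can be joined by the Madelung transform. Indeed, extend $\varrho=|u|^2$ across the gap as a smooth positive function of mean $1$ in $x$. The conditions
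$$\varrho_t+2(\varrho S_x)_x=0,\qquad\int_\T S_x\,dx=2\pi w$$
determine a unique periodic function $S_x$. It is smooth, and it agrees with the given phase gradients on the two intervals. Choose $S(t,0)$ to interpolate the given phases. Then $u=\sqrt\varrho\,e^{iS}$ solves the Schr\"odinger equation with the smooth real potential $(\sqrt\varrho)_{xx}/\sqrt\varrho-S_t-S_x^2$, which vanishes on the two intervals.

To change the winding number, use a multiple of the free solution $1+\zeta+\epsilon e^{-2it}\zeta^2$, where $\zeta=e^{i(x-t)}$ and $\epsilon>0$ is small. As a polynomial in $\zeta$, it has one large root and one root $\zeta(t)=-1-\epsilon e^{-2it}+O(\epsilon^2)$. The analytic periodic function $|\zeta(t)|^2-1$ takes both signs. Hence the winding number jumps from $0$ to $1$ at some isolated time, and back at another. Translating a short piece around the first time into $(0,t_0)$, and joining it to the free solutions $1$ and $e^{i(x-t+t_0)}$, we obtain $V^+$. In the same way we obtain $V^-$, compactly supported in $t_0<t<2t_0$, which steers $e^{ix}$ back to $1$.

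For $\phi\in\T$ and $0\le t\le2t_0$, define
$$V(\phi+t\omega_1,\,t\omega_2,\,x):=V^+(t,x+\phi)+V^-(t,x).$$
This is smooth on $\T^2\times\T$, because it vanishes near $\theta_2=0$. By construction, $U_V(2t_0,(\phi,0))1=e^{i\phi}$. So $U_V(2jt_0,(\phi,0))1=e^{i(j\phi+c_j)}$ with $c_j$ independent of $\phi$, and $g_1(V,2jt_0)\ge j$.

\smallskip
(2) On $L^2(\T)$, take $D=-i\omega_1\partial_x$ and $V=\varepsilon\cos(x-\theta_1)$. Then
$$(U_V(t,\theta)u)(x)=e^{-i\varepsilon t\cos(x-\theta_1-t\omega_1)}\,u(x-t\omega_1),$$
so $g_1(V,T)\ge\varepsilon T$ for every $\varepsilon>0$.

\smallskip
(3) Let $f\in C_c^\infty((0,t_0),\R)$ have integral $\pi/2$. For $\phi\in\T$ and $0\le t\le2t_0$, define
$$H(\phi+t\omega_1,t\omega_2):=f(t)\begin{pmatrix}0&e^{-i\phi}\\e^{i\phi}&0\end{pmatrix}+f(t-t_0)\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Its propagator satisfies $U(2t_0,(\phi,0))e_1=-e^{i\phi}e_1$. As in (1), $\sup\|\partial_{\theta_1}U(2jt_0,\cdot)\|\ge j$.

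Fix an integer $N\ge1$, let $l,a$ run through $\{0,\dots,N-1\}^2$, and put $\theta^l=(\theta+2\pi l)/N$ for $\theta\in\R^2$. The system $H_N(\theta):=N^{-1}\bigoplus_lH(\theta^l)$ has size $m=2N^2$ and propagator $\bigoplus_lU(t/N,\theta^l)$. The matrix $B(\theta):=(N^{-1}e^{ia\cdot\theta^l})_{l,a}\otimes I_2$ is unitary, and all its derivatives have norm at most $1$. We have
$$B\star H_N=D+V,\qquad D:=\diag(a\cdot\omega/N)\otimes I_2,\qquad V:=B^*H_NB .$$
A shift of $\theta$ by $2\pi\Z^2$ only permutes the points $\theta^l\in\T^2$, so $V$ is a function on $\T^2$. It satisfies $\|V\|_s\le C_s/N$. Since $B$ has bounded derivatives, $g_1(V,2jNt_0)\ge j/N-2$. \qed

\end{document}
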